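\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\ra}{\rightarrow}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\kos}{/\!\!/}
\newcommand{\dg}{\rightsquigarrow}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\colim}{\operatorname*{colim}}

\begin{document}

\title[Elliptic factors of Koszul complexes]{Elliptic algebras as factors of Koszul complexes, with applications to homotopy Lie algebras and Betti numbers}
\author{Claude}
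\date{Autonomous unpublished manuscript}


\begin{abstract}
Over a field of characteristic zero, a connected commutative dg algebra is elliptic if its homology and its Andr\'e--Quillen homology are both finite dimensional. We show that every elliptic algebra is a tensor factor of the Koszul complex of an Artinian local ring. The proof uses the Andr\'e--Quillen filtration to build thickenings of the algebra that become null away from a closed point, and then removes higher homology one codimension at a time.

As consequences, the homotopy Lie algebra of an Artinian Gorenstein ring can have central elements in any degree, and a module over such a ring can have Betti numbers $16,12,16,20,16,12,16,20,\dots$. This gives negative answers to questions of Avramov, Halperin, Jacobsson and Ramras.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field of characteristic zero. An augmented commutative dg $k$--algebra has a topological Andr\'e--Quillen homology $TQ$, the derived version of `$I/I^2$', and an augmentation ideal filtration whose layers are the symmetric powers of $TQ$ \cite{KP}. The dual of $TQ$, shifted by one, is a graded Lie algebra $\pi^*$. For an ordinary local ring $R$ this is the homotopy Lie algebra, whose enveloping algebra is $\Ext_R(k,k)$. This paper concerns the values that these invariants can take on ordinary rings.

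Call a dg algebra $A$ \emph{elliptic} if it is free graded-commutative on a finite dimensional space $V=TQ(A)$ in positive homological degrees, its differential is decomposable, and $H_*(A)$ is finite dimensional. The topological counterparts are the models of spheres, Lie groups and homogeneous spaces. In the dictionary between rational homotopy theory and local algebra \cite{AH1}, the elliptic rings are the complete intersections, and their Koszul complexes are exterior algebras on classes of degree one. Several old questions ask, in different ways, whether a local ring can contain any other elliptic piece. Our main theorem says that it can contain any elliptic piece at all. We write $\Lambda_m$ for the exterior algebra on $m$ classes of degree one.

\begin{thm}\label{main}
Let $A$ be elliptic, with top homology in degree $h_A$. For all large $m$ there is an Artinian local $k$--algebra $R$ with residue field $k$, and elements $a_1,\dots,a_n$ of its maximal ideal, $n=m+h_A$, whose Koszul complex satisfies
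$$K(a_1,\dots,a_n;R)\simeq A\otimes\Lambda_m\otimes S,\qquad S=R/(a_1,\dots,a_n),$$
as a dg $k$--algebra. If $H_*(A)$ satisfies Poincar\'e duality, then $R$ can be taken to be Gorenstein.
\end{thm}

When $A=k$, ideals of this kind are quasi-complete intersections \cite{AHS}, and are easy to write down. The difficulty for other $A$ is that $R$ must have no higher homology.

Our first application is to $\pi^*(R)$. Its radical is finite dimensional \cite{FHJLT}. It has been asked since the 1980s whether the center, or even the radical, always lies in degrees $1$ and $2$ \cite{J,AH2,Av2}.

\begin{thm}\label{lie}
For every elliptic $A$, $\pi^*(A)$ is a direct factor of the homotopy Lie algebra of an Artinian local ring. Every finite dimensional Lie algebra concentrated in positive even degrees is a direct factor of $\pi^*(R)$ for some Artinian Gorenstein $R$. For every $i\geq3$ there is an Artinian Gorenstein $R$ with a nonzero central element in $\pi^i(R)$.
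\end{thm}

The second application is to minimal free resolutions. Ramras asked whether a bounded sequence of Betti numbers is eventually constant \cite{Ra}, and Avramov asked whether every sequence of Betti numbers is eventually nondecreasing \cite{Av1}; see \cite[\S4.3]{Av3}. Over complete intersections, bounded Betti numbers are eventually constant \cite{E}. Gasharov and Peeva found resolutions of arbitrary period, and nonperiodic ones, but with constant Betti numbers \cite{GP}.

\begin{thm}\label{betti}
There is an Artinian Gorenstein local $k$--algebra with a finitely generated module whose minimal resolution is periodic, with Betti numbers
$$16,\ 12,\ 16,\ 20,\ 16,\ 12,\ 16,\ 20,\ \dots.$$
For each $c\geq 1$ and each even $p\geq4$, there is a module over such a ring for which $\beta_j/j^{c-1}$ is asymptotic to a positive nonconstant function of $j$ modulo $p$. In particular $\beta_{j+1}<\beta_j$ for infinitely many $j$.
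\end{thm}

Theorem \ref{main} also lets one prescribe the higher Andr\'e--Quillen homology of a surjection of Artinian rings to be that of any elliptic algebra: see Corollary \ref{AQ}. All our results are in characteristic zero, and the rings we obtain are very large.

We construct $R$ as an algebra over $Q=k[[a_1,\dots,a_n]]$, starting from the constant family $Q\otimes A\otimes\Lambda_m$. There are three ideas. The first is to kill Andr\'e--Quillen cohomology classes repeatedly, using only classes divisible by the maximal ideal of $Q$. This barely changes the closed fiber, but elsewhere it produces null maps. The model for this is the lifting theorem of Kuhn and Pereira \cite{KP}, by which a long composite of $TQ$--null maps lifts deep into the augmentation ideal filtration. The second idea is that a module can be changed at a nonclosed point without changing its closed fiber, by perturbing the map of which it is the cone. The third is a counting argument. Modules with unwanted homology along many different lines can cancel one another's homology, because one module can supply material along all the other lines at once.

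The relation used for cancelling is a degeneration order in the sense of \cite{JSZ}, and the counting is in the spirit of the Forster--Swan theorem. Modules with unexpected properties have been obtained by modifying complexes in \cite{RS} and, more recently, by Ma \cite{Ma}. We use none of these results.

Section \ref{general} sets up the framework, states the main constructions, and deduces Theorem \ref{main} from them. Section \ref{apps} contains the applications. The constructions are carried out in \S\ref{deferred}, and three lemmas of a standard nature are proved in Appendix \ref{app}.

\section{General results about Koszul complexes}\label{general}

\subsection{Our algebras and modules}

An \emph{algebra} is a graded-commutative dg $k$--algebra in nonnegative homological degrees. We work up to homotopy: modules are objects of derived categories, and tensor products and pullbacks are derived. An object \emph{lies in $[p,q]$} if its homology vanishes in all other degrees, and is \emph{discrete} if it lies in $[0,0]$. Lengths and supports refer to total homology. We write $B\ltimes W$ for a trivial square-zero extension, and $B\kos x$ for the Koszul complex $B[\epsilon]$ with $d\epsilon=x$. A map of $O$--algebras $C\ra C'$ is \emph{null} if it factors as $C\ra O\ra C'$.

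A \emph{base ring} is one of the rings $Q=Q_r=k[[a_1,\dots,a_r]]$ with $r\geq1$. Its maximal ideal is $\m$, and $\kappa(\p)$, or just $\kappa$, is the residue field at a prime $\p$. The \emph{closed fiber} of a $Q$--module $W$ is
$$KW=k\otimes_QW=K(a_1,\dots,a_r;W).$$
A module is \emph{finite} if its total homology is finitely generated over $Q$. A $Q$--algebra $B$ is \emph{finite} if it is a finite module and $Q\ra H_0(B)_{\rm red}$ is onto. In that case, for $\p$ in the support of $B$, the algebra $B_\p$ is local with residue field $\kappa(\p)$, and $Q/\p$ is a $B$--module. Every $B_\p$--module of length one is a shift $\kappa[j]$.

Let $T^1(B;W)=\Hom_B(L_{B/Q},W[1])$, where $L$ is the cotangent complex. For $W$ connective, a class in this group defines a square-zero extension $B'\ra B$ with fiber $W$ \cite[\S7.4.1]{L}. A map $C\ra B$ lifts to $B'$ exactly when the class restricts to zero in $T^1(C;W)$. The zero class gives $B\ltimes W$, and the construction commutes with base change.

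We use two facts constantly. First, if $B$, $V$ and $W$ are finite, then $\Hom_B(V,W)$ and $T^1(B;W)$ are finitely generated over $Q$ and commute with localization. This holds because $V$ and $L_{B/Q}$ have resolutions with finitely many cells in each degree, and $W$ is bounded. It follows, by induction on length, that every $B_\p$--module of finite length is the localization of a finite $B$--module supported in $V(\p)$. The second fact is the acyclicity lemma.

\begin{lem}\label{acyc}
Let $W$ be finite, with $KW$ in $[0,h]$, and let $\p$ have height $c\leq h$. If $H_i(W_\p)$ has finite length for all $i>0$, then $W_\p$ lies in $[0,h-c]$.
\end{lem}
\begin{proof}
Represent $W$ by a complex of finite free modules in degrees $0,\dots,h$. If the top homology of $W_\p$ is in degree $i>0$, then the cokernel of $d_{i+1}$ over $Q_\p$ has depth $0$ and projective dimension at most $h-i$. So $c\leq h-i$.
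\end{proof}

The next three lemmas are proved in Appendix \ref{app}.

\begin{lem}\label{cover}
Let $O$ be a regular local $k$--algebra, possibly a field, with residue field $\kappa$. Let $C$ be a local $O$--algebra of finite length, with residue field $\kappa$, lying in $[0,q]$ with $q\geq1$. Then there is a finite tower $C_s\ra\dots\ra C_0=C$ of square-zero extensions by modules $\kappa[j]$, $0\leq j<q$, with $C_s$ discrete.
\end{lem}

\begin{lem}\label{torsion}
Let $B$ be finite and $x\in\m$. A finite $B$--module supported in $V(x)$ is the restriction of a $B\kos x^e$--module, for all large $e$.
\end{lem}

\begin{lem}[Claborn--Fossum \cite{CF}]\label{cycles}
In a power series ring $D$ over $k$, every cycle of codimension $i$ is an integral combination of cycles $[D/(f_1,\dots,f_i)]$ of regular sequences.
\end{lem}

\subsection{The Andr\'e--Quillen filtration of an elliptic algebra}

The next lemma is where we use that $TQ(A)$ is finite dimensional. Its tower is the Andr\'e--Quillen filtration of the unit map $k\ra A$, modelled by truncated Weil algebras.

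\begin{lem}\label{weil}
Let $A=k[V]$ be elliptic. There is a finite tower of square-zero extensions $A_s\ra\dots\ra A_1=A$ whose composite is null. Each fiber is an $A$--module which is a finite iterated extension of modules $A[i]$ with $i\geq0$. If $V$ lies in degree one, only $i=0$ occurs.
\end{lem}
\begin{proof}
Let $\tilde A=k[V\oplus dV]$ be the free dg algebra on the graded space $V$, with augmentation ideal $\mathfrak n$. The kernel $I\subseteq\mathfrak n$ of the evident surjection $\tilde A\ra A$ is generated by the elements $dv-d_Av$. Together with $V$, these generate $\tilde A$ freely as a graded algebra. Put $A_j=\tilde A/I^j$. As a graded $A$--module, $I^j/I^{j+1}$ is free on $\Sym^j(V[-1])$. Filtering by the degrees of generators exhibits it as an iterated extension of the stated kind.

Let $s=h_A+1$. The ideal $\mathfrak n$ maps into $A_{>0}$, so the composite of $A_s\ra A$ with the equivalence $A\ra\tau_{\leq h_A}A$ factors through $\tilde A/\mathfrak n^s$. But $\tilde A/\mathfrak n^s\simeq k$, since $\Sym^j(V\oplus dV)$ is acyclic for $j>0$.
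\end{proof}

\begin{notation}\label{not}
Fix $A$ and a tower as in the lemma. Fix $m\geq\max(2,h_A)$ such that only shifts $A[i]$ with $i\leq m-1$ occur in it. Put
$$F'=A\otimes\Lambda_{m-1},\qquad F=A\otimes\Lambda_m,\qquad h=h_A+m.$$
Then $F$ lies in $[0,h]$, and $H_j(F')\neq0$ for every $0\leq j\leq h-1$.
\end{notation}

\begin{ex}\label{three}
Let $A$ be exterior on a class $\zeta$ of degree $3$. Then $A_2=k[\zeta,u]/(u^2)$ with $d\zeta=u$, an extension of $A$ by $A[2]$. It is equivalent to the exterior subalgebra on $\zeta u$, so $A_2\ra A$ is already null. Thus we may take $m=3$ and $h=6$.
\end{ex}

\begin{defn}
A finite algebra $B$ with a map $KB\ra F$ is \emph{standard} if this map is equivalent, over $F$, to the projection $F\otimes S\ra F$ for some discrete Artinian local $k$--algebra $S$ with residue field $k$. A finite $B$--module $W$ is \emph{standard} if $KW\simeq F^s$ as a $KB$--module, for some $s$.
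\end{defn}

\begin{lem}\label{ext}
If $B$ and $W$ are standard, so is any square-zero extension $B'$ of $B$ by $W$ whose class lies in $\m T^1(B;W)$.
\end{lem}
\begin{proof}
The class vanishes on closed fibers, so $KB'\simeq KB\ltimes F^s\simeq F\otimes(S\ltimes k^s)$.
\end{proof}

\subsection{Thickenings}

The following proposition is proved in \S\ref{thick proof}.

\begin{prop}\label{thick}
For each base ring $Q$ there is a tower
$$\dots\ra B_2(Q)\ra B_1(Q)\ra B_0(Q)=Q\otimes F$$
of standard algebras with the following properties.

\noindent{\bf (a)} For each local $k$--algebra map $f:Q\ra Q'$ and each $\nu$, there is a map $B_\nu(Q')\ra Q'\otimes_QB_\nu(Q)$ over $Q'\otimes F$.

\noindent{\bf (b)} If $Q=Q_1$, with fraction field $\kappa$, then $\kappa\otimes_QB_\nu\ra\kappa\otimes F$ is null for large $\nu$.

\noindent{\bf (c)} If $\p\neq\m$ has height $c<h$, and $M$ is a discrete $Q_\p$--module of finite length, then the tower $\{H_{h-c}(B_\nu\otimes_QM)\}_\nu$ is pro-zero.

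\noindent{\bf (d)} For all $\nu$ and $e\geq1$, there is a finite algebra $R$ supported in $V(a_1)$, and a map $R\ra B_\nu\kos a_1^e$ whose closed fiber is the inclusion $KB_\nu\ra KB_\nu\otimes\Lambda_1$.
\end{prop}

A $B_\nu$--module is also a $B_\mu$--module for $\mu\geq\nu$, and we increase $\nu$ as needed. We regard $Q$--modules as $B_\nu$--modules through the augmentation $B_\nu\ra Q$. By (a), $f^*W=Q'\otimes_QW$ is a $B_\nu(Q')$--module when $W$ is a $B_\nu(Q)$--module, and it is standard if $W$ is.

\subsection{Changing a module at one point}

Let $B$ be finite. On $B_\p$--modules of finite length, let $\dg$ be the reflexive transitive relation generated by
$$G_1\oplus G_2\dg G\quad\text{whenever there is a triangle } G_1\ra G\ra G_2.$$
This relation is compatible with direct sums and with exact functors preserving finite length. It preserves the Euler characteristic $\chi$. One has $G\oplus G[1]\dg0$, and $\bigoplus_j\kappa[j]^{l_j}\dg G$ if $l_j$ is the length of $H_j(G)$.

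\begin{lem}\label{twist}
Let $W$ be a finite $B$--module and $\p\neq\m$. Suppose that $W_\p$ has finite length and that $W_\p\dg G$. Then there is a finite $B$--module $W'$ with $KW'\simeq KW$ as $KB$--modules, $W'_\p\simeq G$, and $W'_\q\simeq W_\q$ for all primes $\q\not\supseteq\p$.
\end{lem}
\begin{proof}
We may assume that $W_\p\simeq G_1\oplus G_2$ and that $G$ is the cone of a map $G_2[-1]\ra G_1$. Choose a finite $W_2$, supported in $V(\p)$, that localizes to $G_2$. Choose a map $W\ra W_2$ that localizes to a unit times the projection, and let $V$ be its fiber. Then $V_\p\simeq G_1$, and $W$ is the cone of a map $\partial:W_2[-1]\ra V$ with $\partial_\p=0$.

Choose $\alpha:W_2[-1]\ra V$ that localizes to a unit times the map defining $G$, and choose $t\in\m\setminus\p$. Put $W'=\cone(\partial+t\alpha)$. Then $W'_\p\simeq G$. The closed fiber is unchanged because $K(t\alpha)=0$. Away from $V(\p)$, both $W$ and $W'$ agree with $V$.
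\end{proof}

\begin{lem}\label{cancel}
Let $J$ be a $B_\p$--module of finite length lying in $[0,q]$, $q\geq1$. Suppose there is a map $J'\ra J$, onto on $H_0$, with $J'$ of finite length and lying in $[0,q-1]$. Then there are $v_0,\dots,v_q\geq1$ with
$$J\oplus\bigoplus_{j=0}^q\kappa[j]^{v_j}\dg0.$$
\end{lem}
\begin{proof}
The cone $J''$ of $J'\ra J$ lies in $[1,q]$. So $J'[1]$ and $J''[-1]$ both lie in $[0,q]$, and can be assembled from modules $\kappa[j]$ with $0\leq j\leq q$. Now
$$J\oplus J'[1]\oplus J''[-1]\dg J''\oplus J''[-1]\dg0.$$
Adding pairs $\kappa[j]\oplus\kappa[j+1]$ makes every $v_j$ positive.
\end{proof}

\subsection{Standard modules with prescribed support}

The next theorem, proved in \S\ref{module proof}, is the heart of the paper.

\begin{thm}\label{modules}
Let $1\leq c<h$ and $0\leq j\leq h-c$, and let $\p=(a_1,\dots,a_c)\subset Q_{c+1}$. For large $\nu$ there is a standard $B_\nu(Q_{c+1})$--module $W_{c,j}$, with support $V(\p)$, such that $(W_{c,j})_\p\simeq\kappa(\p)[j]$.
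\end{thm}

Using Lemma \ref{torsion} repeatedly, fix $\nu$ and $e\geq 1$ such that every $W_{c,j}$ is a module over $B_\nu(Q_{c+1})\kos(a_1^e,\dots,a_c^e)$. For the rest of this section put
$$Q=Q_h,\qquad B=B_\nu(Q),\qquad \bar B_r=B\kos(a_1^e,\dots,a_r^e).$$

By an \emph{$r$--sequence} we mean a regular sequence $f=(f_1,\dots,f_c)$ in $\m$, with $1\leq r\leq c<h$, that begins with $a_1,\dots,a_r$. Extend it to a regular sequence $(f,g)$ in $\m$, and pull $W_{c,j}$ back along the resulting flat map $Q_{c+1}\ra Q$. For $0\leq j\leq h-c$ this gives a $\bar B_r$--module $W_{f,j}$, standard over $B$ and supported on $V(f)$, with
\begin{equation}\label{Wf}
(W_{f,j})_\q\simeq(Q/(f))_\q[j]\quad\text{for every minimal prime $\q$ of $(f)$.}
\end{equation}
By prime avoidance, each prime $\p\supseteq(a_1,\dots,a_r)$ of height $c<h$ contains an $r$--sequence of length $c$ that generates $\p Q_\p$.

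\subsection{Models, and the proof of the main theorem}

\begin{defn}
For $1\leq r\leq h$, an \emph{$r$--model} is a finite algebra $R$, supported in $V(a_1,\dots,a_r)$, with a map $R\ra\bar B_r$ satisfying the following condition. On closed fibers it factors as $KR\ra KB\ra KB\otimes\Lambda_r=K\bar B_r$, and the composite $KR\ra KB\ra F$ makes $R$ standard.
\end{defn}

If $R$ is an $r$--model and $f$ is an $r$--sequence, then $W_{f,j}$ is a standard $R$--module. Both parts of the next proposition are proved in \S\ref{model proof}.

\begin{prop}\label{models}
Let $1\leq r<h$.

\noindent{\bf (a)} If there is an $r$--model, then there is a discrete $r$--model.

\noindent{\bf (b)} If there is a discrete $r$--model, then there is an $(r+1)$--model.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{thick}(d) gives a $1$--model, so there is an $h$--model $R$. It has finite length, and so it is discrete by Lemma \ref{acyc}. Thus $R$ is an Artinian local ring with $KR\simeq F\otimes S$. Taking $H_0$ shows that $S=R/\m R$.

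Let $R^\vee=\operatorname{RHom}_Q(R,Q)[h]$. This is the injective hull of $k$ over $R$, so $R\ltimes R^\vee$ is Gorenstein. Write $(-)^*$ for the $k$--dual. If $H_*(A)$ has Poincar\'e duality, then $F^*[h]\simeq F$ as $F$--modules. So $K(R^\vee)\simeq(KR)^*[h]\simeq F\otimes S^*$ as $KR$--modules, and $K(R\ltimes R^\vee)\simeq F\otimes(S\ltimes S^*)$.
\end{proof}

\section{Applications to local rings}\label{apps}

\subsection{Homotopy Lie algebras}

We recall how $\pi^*$ is computed \cite{Av1}, \cite[\S\S7.2, 10.2]{Av3}. A complete local algebra has a minimal model $k[[Y_0]][Y_1,Y_2,\dots]$, with decomposable differential, which is unique up to isomorphism. Then $\pi^i$ is dual to the span of $Y_{i-1}$, and the bracket is dual to the quadratic part of the differential. In particular $\pi^*$ takes tensor products to products.

\begin{prop}\label{cube}
In Theorem \ref{main} one can arrange that $a_1,\dots,a_n$ is part of a minimal generating set of the maximal ideal of $R$, and that
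$$\pi^*(R)\cong\pi^*(A)\times\pi^*(\Lambda_m)\times\pi^*(S)\times\mathfrak a,$$
where $\mathfrak a$ is abelian and concentrated in degree one.
\end{prop}
\begin{proof}
Take $R$ as in the theorem, viewed as an algebra over $Q=Q_n$. Choose $Q[[Y_0]]\ra R$ so that $Y_0$ minimally generates the maximal ideal of $S$. Adjoin variables minimally to get a model $Q[[Y_0]][Y_{\geq1}]\simeq R$. Its reduction modulo $\m$ is the minimal model of $KR$.

Now base change along the finite flat map $Q\ra Q$, $a_i\mapsto a_i^3$. We obtain an Artinian local ring $R'$ with $KR'\simeq KR$, which is Gorenstein if $R$ is. The differential of its model agrees with that of the minimal model of $KR$ modulo $(a_1^3,\dots,a_n^3)$. So this model is minimal, on the generators $a_i$ and $Y$, and the quadratic part of its differential is that of $KR$. Replace $R$ by $R'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lie}]
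The first statement follows from the proposition. If $\mathfrak l$ is finite dimensional and lies in positive even degrees, its Chevalley--Eilenberg algebra $A$ is an exterior algebra on finitely many odd generators. So $A$ is elliptic, it has Poincar\'e duality, and $\pi^*(A)=\mathfrak l$. This also gives central elements in all even degrees. For odd $i\geq3$, take $A=k[t,z]$ with $|t|=i-1$ and $dz=t^3$. Then $H_*(A)=k[t]/(t^3)$, and $\pi^*(A)$ is abelian and nonzero in degree $i$.
\end{proof}

\subsection{Betti numbers}

\begin{proof}[Proof of Theorem \ref{betti}]
Let $A$ be exterior on classes $\zeta_1,\dots,\zeta_c$ of degree $p-1$. Take a Gorenstein $R$ as in Proposition \ref{cube}, with maximal ideal $\m_R$, and let $C=K(a_1,\dots,a_n;R)$ be the actual Koszul complex. Choose cycles $z_i\in C$ representing the $\zeta_i$. Since $a_1,\dots,a_n$ are linearly independent modulo $\m_R^2$, every cycle of positive degree lies in $\m_RC$. Therefore
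$$X=C[w_1,\dots,w_c],\qquad |w_i|=p,\quad dw_i=z_i,$$
is a minimal complex of free $R$--modules. The ranks of its terms have generating function $(1+x)^n/(1-x^p)^c$.

As $H_*(C)$ is free over $A$, we have $H_*(X)=H_*(C)\otimes_Ak=\Lambda_m\otimes S$, which vanishes above degree $m$. Choose $i\geq n$ divisible by $p$. Then $X_{\geq i}$ is, up to a shift, the minimal resolution of the cokernel of $X_{i+1}\ra X_i$. The Betti numbers of this module satisfy
$$\beta_j\sim\frac{j^{c-1}}{p^{c-1}(c-1)!}\,\sigma(j),\qquad\text{where }\ \sigma(j)=\sum_{l\equiv j\ (\mathrm{mod}\ p)}\binom nl.$$
Each $\sigma(j)$ is positive, since $n\geq p$. If $\omega$ is a primitive $p$th root of unity, then $\sum_{j=0}^{p-1}\sigma(j)\omega^j=(1+\omega)^n\neq0$, so $\sigma$ is not constant. Being periodic, it has a strict descent in each period. Hence $\beta_{j+1}<\beta_j$ infinitely often.

When $c=1$ we have $\beta_j=\sigma(j)$ exactly, and the chain map $\partial/\partial w_1$ shows that the resolution is periodic. For $p=4$ we may take $n=6$ by Example \ref{three}. Then $\sigma(0),\dots,\sigma(3)$ are $16,12,16,20$.
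\end{proof}

\subsection{Andr\'e--Quillen homology}

\begin{cor}\label{AQ}
For every elliptic $A$ there is a surjection $R\ra S$ of Artinian local $k$--algebras whose Andr\'e--Quillen homology satisfies
$$D_i(S/R;M)\cong TQ(A)_{i-1}\otimes M$$
for all $i\geq3$ and all discrete $S$--modules $M$.
\end{cor}
\begin{proof}
Take $R$ and $S$ from Theorem \ref{main}, and factor the surjection as $R\ra KR\ra S$. The cotangent complex of the first map is free on generators of degree one. The second map is a base change of $F\ra k$, so its cotangent complex is $S\otimes TQ(F)[1]$. Apply the transitivity triangle.
\end{proof}

Quillen conjectured that Andr\'e--Quillen homology which vanishes in all large degrees already vanishes above degree two \cite[(5.6)]{Q}. This holds for algebra retracts \cite{AI} and in positive characteristic \cite{Sch}. The corollary shows that those hypotheses cannot be dropped.

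\section{Deferred proofs}\label{deferred}

\subsection{Construction of the thickenings}\label{thick proof}

Let $Q=Q_r$ and $P=Q\otimes F'$. Put $T_0=P$. Given $T_\nu\ra P$, choose finitely many generators $\theta_1,\dots,\theta_s$ of the $Q$--module $\m T^1(T_\nu;P)$. Let $T_{\nu+1}$ be the square-zero extension of $T_\nu$ by $P^s$ that they define. Then
\begin{equation}\label{dies}
\m T^1(T_\nu;P)\ra T^1(T_{\nu+1};P)\quad\text{is zero.}
\end{equation}
We treat the last exterior generator of $F$ separately. Put
$$N_\nu=\bigl(Q[b_1,\dots,b_r]/(b_1,\dots,b_r)^{\nu+1}\bigr)\kos\textstyle\sum_i a_ib_i,\qquad B_\nu=N_\nu\otimes_QT_\nu,$$
and let $\eta$ be the Koszul variable of $N_\nu$. As in Lemma \ref{ext}, $KT_\nu\simeq F'\otimes S$ over $F'$, for some $S$. Also $KN_\nu=\Lambda_1\otimes k[b]/(b)^{\nu+1}$. So $B_\nu$ is standard.

\begin{lem}\label{null}
Let $\p\neq\m$ have height $c$, and put $O=Q_\p$ and $X_\nu=(T_\nu)_\p$.

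\noindent{\bf (a)} The map $X_\nu\ra O\otimes F'$ is null for large $\nu$.

\noindent{\bf (b)} For $0\leq j<h-c$, one has $\colim_\nu T^1(X_\nu;\kappa(\p)[j])=0$.
\end{lem}
\begin{proof}
Here $T^1$ is taken over $O$. Call a module $G$ over some $X_\nu$ \emph{effaceable} if $\colim_\mu T^1(X_\mu;G)=0$. Effaceable modules are closed under extensions and retracts. A map $X_\nu\ra C$ lifts, after increasing $\nu$, through any square-zero extension of $C$ by an effaceable module. Since $\m O=O$, (\ref{dies}) shows that $O\otimes F'$ is effaceable.

Apply Lemma \ref{weil} to $\Lambda_{m-1}$, and tensor the resulting tower with $O\otimes A$. All its fibers are built from copies of $O\otimes F'$. So, for large $\nu$, the map $X_\nu\ra O\otimes F'$ lifts through the tower, and hence factors as
$$X_\nu\ra O\otimes A\ra O\otimes A\otimes\Lambda_{m-1}.$$
As an $X_\nu$--module, $O\otimes F'$ therefore has $(O\otimes A)[i]$ as a retract for each $0\leq i\leq m-1$, and these modules are effaceable. By the choice of $m$, the map $X_\nu\ra O\otimes A$ now lifts, for large $\nu$, through the tower fixed in Notation \ref{not}, tensored with $O$. This proves (a).

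By (a), $O\otimes F'$ is a sum of shifts of $O$ as an $X_\nu$--module. Every $O[i]$ with $0\leq i\leq h-1$ occurs, and so is effaceable. The Koszul resolution builds $\kappa(\p)[j]$ from modules $O[i]$ with $j\leq i\leq j+c$. This proves (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{thick}]
(a) Write $f(a_i)=\sum_lf_{il}a'_l$. Then $b'_l\mapsto\sum_if_{il}b_i$ and $\eta\mapsto\eta$ define a map $N_\nu(Q')\ra Q'\otimes_QN_\nu(Q)$. Next, suppose given $T_\nu(Q')\ra Q'\otimes_QT_\nu(Q)$ over $Q'\otimes F'$. Since $f$ is local, the classes defining $Q'\otimes_QT_{\nu+1}(Q)$ restrict to classes in $\m'T^1(T_\nu(Q');Q'\otimes F')$. By (\ref{dies}) these vanish on $T_{\nu+1}(Q')$, so the map lifts to the next stage. Tensor the two maps together.

(b) The algebra $\kappa\otimes_QN_1$ is equivalent to its exterior subalgebra on $b_1\eta$, and this class maps to zero in $\kappa\otimes_QN_0$. So $\kappa\otimes_QN_1\ra\kappa\otimes\Lambda_1$ is null. Combine this with Lemma \ref{null}(a).

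(c) Put $q=h-c$. By induction on length we may assume that $M=\kappa=\kappa(\p)$. Fix $\nu$, and apply Lemma \ref{cover} to the $\kappa$--algebra $C=\tau_{\leq q}(T_\nu\otimes_Q\kappa)$. By Lemma \ref{null}(b), for large $\mu$ the map $X_\mu\ra C$ lifts to the discrete $\kappa$--algebra $C_s$. So $T_\mu\otimes_Q\kappa\ra C$ factors through $C_s$, and
$$H_q(T_\mu\otimes_Q\kappa)\ra H_q(T_\nu\otimes_Q\kappa)$$
is zero. Since $\p\neq\m$, the linear form $\sum a_ib_i$ is nonzero over $\kappa$. Hence $H_1(N_\mu\otimes_Q\kappa)=(b)^\mu\eta$, which maps to zero in $H_1(N_\nu\otimes_Q\kappa)$ for $\mu>\nu$. As $N_\mu\otimes_Q\kappa$ lies in $[0,1]$, the K\"unneth formula finishes the proof.

(d) Define $R$ in the same way as $B_\nu$, but with $d\eta=a_1^{e+1}+\sum a_ib_i$. The $b_i$ are nilpotent, so $R$ is supported in $V(a_1)$. Map $R$ to $B_\nu\kos a_1^e=B_\nu[\epsilon]$ by $\eta\mapsto\eta+a_1\epsilon$.
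\end{proof}

\subsection{Construction of the modules}\label{module proof}

\begin{proof}[Proof of Theorem \ref{modules}]
We use induction on $c$. Put $q=h-c\geq1$.

\smallskip
\noindent\emph{Step 1: pairs.} For each $0\leq j\leq q$ there is a standard $B_\nu(Q_c)$--module $E_j$, supported on $V(a_1,\dots,a_{c-1})$, whose localization at the prime $(a_1,\dots,a_{c-1})$ is $\kappa[j]\oplus\kappa[j+1]$.

For $c>1$, take $E_j=W_{c-1,j}\oplus W_{c-1,j+1}$. For $c=1$, Proposition \ref{thick}(b) shows that, for large $\nu$, the standard module $Q_1\otimes F$ has generic fiber
$$\bigoplus_{i=0}^{h-1}(\kappa[i]\oplus\kappa[i+1])^{\dim H_i(F')}.$$
All the exponents are positive. Use Lemma \ref{twist} to cancel every pair except one with $i=j$.

\smallskip
\noindent\emph{Step 2: a module on two lines.} Write $s=a_c$ and $t=a_{c+1}$, and let $D=Q_c/(a_1,\dots,a_{c-1})=k[[s]]$. Choose a map $E_j\ra D[j+1]$ that becomes a unit times the projection when $s$ is inverted, and let $V_j$ be its fiber. Then $E_j$ is the cone of a map $\partial:D[j]\ra V_j$ that vanishes when $s$ is inverted. Choose also a map $u:D[j]\ra V_j$ that becomes an equivalence when $s$ is inverted. Pull all this back along $Q_c\subset Q_{c+1}$, and define
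$$U_j=\cone(\partial+tu).$$
Then $KU_j\simeq KE_j$, so $U_j$ is standard. Also
\begin{equation}\label{shed}
U_j[s^{-1}]\simeq\bigl(Q_{c+1}/(a_1,\dots,a_{c-1},t)\bigr)[s^{-1}][j],
\end{equation}
and $U_j$ is supported in $V(a_1,\dots,a_{c-1},st)$. At $\p=(a_1,\dots,a_{c-1},s)$, the module $J_j=(U_j)_\p$ has finite length. It lies in $[0,q]$ by Lemma \ref{acyc}.

\smallskip
\noindent\emph{Step 3: the cost of cancelling $J_j$.} Let $O=(Q_{c+1})_\p$. Since $J_j$ has finite length, $H_0(J_j)=\colim_l\Hom_O(O/\p^lO,J_j)$. So there is a discrete $O$--module $M$ of finite length, and a map of $B_\nu$--modules $B_\nu\otimes M\ra J_j$ that is onto on $H_0$. Here tensor products are over $Q_{c+1}$.

By Proposition \ref{thick}(c), for large $\mu$ the composite $B_\mu\otimes M\ra J_j$ is zero on $H_q$. As $J_j$ lies in $[0,q]$, this composite then factors through $\tau_{\leq q-1}(B_\mu\otimes M)$. Replace $\nu$ by a $\mu$ that works for all $j$. Lemma \ref{cancel} now gives positive integers $v_{j,i}$ with
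\begin{equation}\label{cost}
J_j\oplus\bigoplus_{i=0}^q\kappa(\p)[i]^{v_{j,i}}\dg0\qquad(0\leq j\leq q).
\end{equation}
Put $v_i=\sum_jv_{j,i}$.

\smallskip
\noindent\emph{Step 4: many lines.} Fix the degree $j_0$ for which we want $W_{c,j_0}$. Choose $\rho$ larger than all the $v_i$. For $0\leq l\leq\rho$ let
$$\lambda_l=s-lt,\qquad \p_l=(a_1,\dots,a_{c-1},\lambda_l).$$
These primes are distinct, and $\p_0=\p$. For $1\leq l\leq\rho$ and $0\leq j\leq q$, let
$$g_{l,j}=\lambda_{l+1}\lambda_{l+2}\cdots\lambda_{l+v_j},$$
with the indices read modulo $\rho$ in $\{1,\dots,\rho\}$. Then multiply the single element $g_{1,j_0}$ by $\lambda_0$. Each $g_{l,j}$ lies in $\m$, is squarefree, and is prime to $\lambda_l$. Let $f_{l,j}$ be the flat local endomorphism of $Q_{c+1}$ that fixes $a_1,\dots,a_{c-1}$ and sends $s$ to $\lambda_l$ and $t$ to $g_{l,j}$. Consider the standard module
$$W=\bigoplus_{l=1}^\rho\bigoplus_{j=0}^qf_{l,j}^*U_j.$$

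The summand $f_{l,j}^*U_j$ is supported on $V(\p_l)$ and on those $V(\p_{l'})$ for which $\lambda_{l'}$ divides $g_{l,j}$. At each such $\p_{l'}$ it is $\kappa(\p_{l'})[j]$, by (\ref{shed}). At $\p_l$ it is the image $J_{l,j}$ of $J_j$ under base change along the map $O\ra(Q_{c+1})_{\p_l}$ induced by $f_{l,j}$. This base change is exact and takes $\kappa(\p)$ to $\kappa(\p_l)$, so it preserves the relation (\ref{cost}).

For $l\geq1$, the element $\lambda_l$ divides exactly $v_j$ of $g_{1,j},\dots,g_{\rho,j}$. Therefore
$$W_{\p_l}\simeq\bigoplus_{j=0}^qJ_{l,j}\ \oplus\ \bigoplus_{i=0}^q\kappa(\p_l)[i]^{v_i}\dg0\qquad(1\leq l\leq\rho),$$
while $W_{\p_0}\simeq\kappa(\p)[j_0]$. Apply Lemma \ref{twist} at $\p_1,\dots,\p_\rho$ in turn. The result is a standard module with support $V(\p)$, unchanged at $\p$. This is $W_{c,j_0}$.
\end{proof}

\subsection{Improving models}\label{model proof}

In this subsection $Q=Q_h$.

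\begin{proof}[Proof of Proposition \ref{models}(a)]
Let $R$ be an $r$--model. By Lemma \ref{ext}, any square-zero extension of $R$ by a module $W_{f,j}$, with $f$ an $r$--sequence and with class in $\m T^1$, is again an $r$--model.

Let $r\leq c<h$, and suppose that $R_\q$ is discrete for all primes $\q$ of height less than $c$. This is automatic when $c=r$. We arrange that the same holds in height $c$. Only finitely many primes of height $c$ carry higher homology, and that homology has finite length. Suppose there are some. Let $q\geq1$ be the largest degree in which it occurs, and choose $\p$ of height $c$ with $H_q(R_\p)\neq0$. By Lemma \ref{acyc}, $q\leq h-c$.

Put $O=Q_\p$ and $C=\tau_{\leq q}(R_\p\otimes_OO/\p^lO)$. The Artin--Rees lemma, applied to the $q$--cycles of a finite free complex representing $R_\p$, shows that $H_q(R_\p)\ra H_q(C)$ is injective for large $l$. Pull the tower of Lemma \ref{cover} back along $R_\p\ra C$. We get a finite tower of square-zero extensions of $R_\p$ by modules $\kappa(\p)[j]$, with $0\leq j<q$. Its last term $R_\p\times_CC_s$ lies in $[0,q-1]$, by the Mayer--Vietoris sequence.

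Choose an $r$--sequence $f$ of length $c$ in $\p$ that generates $\p O$. By (\ref{Wf}), $(W_{f,j})_\p\simeq\kappa(\p)[j]$. Now $T^1$ commutes with localization, and $\m O=O$. So, up to a unit, the class of the first extension in the tower comes from $\m T^1(R;W_{f,j})$. It therefore defines an $r$--model whose localization at $\p$ is the first term of the tower. Continuing up the tower, we reach an $r$--model $R'$ with $R'_\p$ in $[0,q-1]$.

Nothing has changed at primes of height less than $c$. At any other prime $\q$ of height $c$, the modules used lie in degrees less than $q$, so $H_i(R'_\q)$ injects into $H_i(R_\q)$ for $i\geq q$. After finitely many repetitions we have lowered $q$, and eventually $R$ is discrete in height $c$.

Once this has been done for $c=h-1$, the higher homology of $R$ has finite length. It vanishes by Lemma \ref{acyc}, applied at $\m$.
\end{proof}

For part (b) we first construct a module.

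\begin{lem}\label{Z}
If $R$ is a discrete $r$--model with $r<h$, then there is an $R$--module $Z$ of finite length with $KZ\simeq KR\oplus F^s$ as $KR$--modules, for some $s$.
\end{lem}
\begin{proof}
Start with $Z=R$. Suppose that $Z$ is finite, has closed fiber of the required form, and has support of codimension at least $c$, where $r\leq c<h$. We raise the codimension. Put $q=h-c\geq1$.

The cycle $\sum\chi(Z_\p)[\p]$, summed over the primes of height $c$, is a cycle on the power series ring $Q/(a_1,\dots,a_r)$. By Lemma \ref{cycles}, it is an integral combination of cycles $[Q/(f)]$ of $r$--sequences. Adding modules $W_{f,0}$ and $W_{f,1}$ to $Z$, we may assume that $\chi(Z_\p)=0$ for all $\p$ of height $c$.

Let $\p$ be one of the finitely many primes of height $c$ in the support of $Z$. The module $Z_\p$ lies in $[0,q]$ by Lemma \ref{acyc}. Since $R_\p$ is discrete, a finite sum of copies of $R_\p/\p^lR_\p$ maps to $Z_\p$ surjectively on $H_0$, for large $l$. So Lemma \ref{cancel} gives $Z_\p\oplus\bigoplus\kappa[j]^{v_j}\dg0$. Here $\sum(-1)^jv_j=0$, so $\sum v_jx^j=(1+x)\sum_{j<q}u_jx^j$ for some integers $u_j$. Adding pairs $\kappa[j]\oplus\kappa[j+1]$, we may assume that all $u_j\geq0$.

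Choose an $r$--sequence $f$ of length $c$ in $\p$ that generates $\p Q_\p$, and add $\bigoplus_{j<q}(W_{f,j}\oplus W_{f,j+1})^{u_j}$ to $Z$. At $\p$ this supplies $\bigoplus\kappa[j]^{v_j}$. At any other prime of height $c$ it supplies a module of the form $G\oplus G[1]$, by (\ref{Wf}). After doing this for each of the original primes $\p$, we have $Z_\q\dg0$ for all $\q$ of height $c$. Lemma \ref{twist} now removes these primes from the support.
\end{proof}

\begin{proof}[Proof of Proposition \ref{models}(b)]
Let $R$ be a discrete $r$--model, let $Z$ be as in Lemma \ref{Z}, and put $t=a_{r+1}$. By Lemma \ref{torsion}, $Z$ is a module over $R\kos t^N$ for some $N\geq e$. Let $C=R\kos t^{N+1}=R[\epsilon]$. It acts on $Z$ through the map $C\ra R\kos t^N$ given by $\epsilon\mapsto t\epsilon$. Thus $KC=KR\otimes\Lambda_1$ acts on $KZ$ through the projection to $KR$.

Choose $z\in H_0(Z)$ that maps to $(1,0)\in H_0(KR\oplus F^s)$. Since $L_{C/R}\simeq C[1]$, the class $z$ defines a square-zero extension $R'$ of $C$ by $Z$. Explicitly, $R'$ is $C\ltimes Z$ with the differential changed so that $d\epsilon=t^{N+1}+z$. It is finite and supported in $V(a_1,\dots,a_{r+1})$. Its closed fiber is
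$$KR'\simeq KR\ \oplus\ KR\,\epsilon\ \oplus\ KR\,z\ \oplus\ F^s,\qquad d\epsilon=z.$$
The two middle summands form an acyclic ideal, so $KR'\simeq KR\ltimes F^s$, and $R'$ is standard.

Finally, map $R'\ra C\ra\bar B_r\kos t^e=\bar B_{r+1}$ by $\epsilon\mapsto t^{N+1-e}\epsilon$. On closed fibers this sends $\epsilon$ to zero, so it factors through $KR\ra KB$. Hence $R'$ is an $(r+1)$--model.
\end{proof}

\appendix
\section{Three standard lemmas}\label{app}

\begin{proof}[Proof of Lemma \ref{cover}]
Let $x_i$ be a regular system of parameters of $O$. Send variables $y_i$ to generators of the maximal ideal of $H_0(C)$. For large $l$, the elements $x_i^l$ and $y_i^l$ are boundaries in $C$. So the discrete algebra $C'=O[y]\kos(x_i^l,y_i^l)$ maps to $C$, surjectively on $H_0$. The fiber $I$ of this map has finite length and lies in $[0,q-1]$.

We factor $C'\ra C$ by induction on the length of $I$. Let $H_j(I)$ be the lowest nonzero homology. The Hurewicz theorem for the cotangent complex \cite[\S7.4.3]{L} gives
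$$H_{j+1}(L_{C/C'}\otimes_C\kappa)\cong H_j(I)\otimes_{H_0(C')}\kappa\neq0.$$
A nonzero functional on this space defines a factorization $C'\ra C_1\ra C$, where $C_1$ is a square-zero extension of $C$ by $\kappa[j]$ and the map of fibers $I\ra\kappa[j]$ is onto on $H_j$. The fiber of $C'\ra C_1$ again lies in $[0,q-1]$, and has smaller length.
\end{proof}

\begin{proof}[Proof of Lemma \ref{torsion}]
Write $C_e=B\kos x^e$, with transition maps $C_{e+1}\ra C_e$ given by $\epsilon\mapsto x\epsilon$. The claim is clear for modules with homology in a single degree. By induction on the Postnikov tower, it suffices to show that any $B$--linear map $V\ra W$ between $C_e$--modules comes from a $C_{2e}$--linear map.

Such a map corresponds to a $C_e$--linear map $C_e\otimes_BV\ra W$. The fiber of the counit $C_e\otimes_BV\ra V$ is $V[1]$, so the obstruction lies in $\Hom_{C_e}(V[1],W)$. Passing from $e$ to $2e$ multiplies this fiber by $x^e$, which kills the obstruction.
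\end{proof}

\begin{proof}[Proof of Lemma \ref{cycles}]
We use induction on $\dim D$; the case $i=0$ is trivial. Let $\p$ have height $i\geq1$. After a linear change of variables, $D=D'[[x]]$ and $\p$ contains a Weierstrass polynomial in $x$. Then $\p'=\p\cap D'$ has height $i-1$, and by induction $[\p']=\sum\pm[D'/(f)]$ for certain regular sequences $f$.

Choose $g\in D'[x]$ that reduces to a nonzero multiple of the minimal polynomial of $x\in\kappa(\p)$ over $\kappa(\p')$. By prime avoidance, we can take $g$ to be nonzero modulo every minimal prime of every $(f)$. Then
$$\sum\pm[D/(f,g)]=[D/(\p',g)].$$
A component of the right side that dominates $V(\p')$ contains the Weierstrass polynomial, and so it is $\p$, with multiplicity one. The other components are extended from primes of height $i$ in $D'$, and are covered by the induction.
\end{proof}

\end{document}
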